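\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{qu}[thm]{Question}

\newcommand\eps{\varepsilon}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\CAT{\mathrm{CAT}}

\title[Finite unfoldings]{Finite unfoldings of polyhedra and billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We glue finitely many copies of a compact space along a family of walls, and
determine when this can be done with curvature bounded above. It follows that
finitely many copies of any convex polytope, in any dimension, form a closed
nonpositively curved pseudomanifold, and that every semi-dispersing billiard
without cusps has a compact unfolding. This solves a problem of Burago,
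Ferleger, and Kononenko.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

A billiard trajectory in a square becomes a straight line if the table is
reflected at each collision. Four copies of the square are enough for this
purpose: they close up to a flat torus, on which all trajectories appear as
geodesics. Other convex polygons can be treated in the same way if one admits
cone points. With enough copies around each vertex, all cone angles are at
least $2\pi$, and the resulting closed surface is nonpositively curved in the
sense of Alexandrov.

Burago, Ferleger, and Kononenko discovered that nonpositive curvature persists
for tables of any dimension that are bounded by convex walls, provided that a
new copy is attached after every collision~\cite{BFK}. This was the key to
their solution of Sinai's problem on the number of collisions of hard balls.
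However, such a space either accommodates a single sequence of collisions, or
else it consists of infinitely many copies and fails to be locally compact at
the corners. They asked for an analogue of the torus~\cite{BFK-survey,Bur}:
{\em Can finitely many copies of a given polyhedron, or of a given billiard,
be glued along their walls into a nonpositively curved space without
boundary?} The answer was known to be positive for polyhedra of dimension
three~\cite{BFKK}, and for simplices of any dimension~\cite{JS}. The history of
the problem is reviewed in Section~\ref{sec:related}.

We answer the question in all dimensions. For an arbitrary compact length
space with finitely many walls, three local conditions are necessary and
sufficient for the existence of a finite unfolding with curvature bounded above
(Theorem~\ref{Thm:main}). They hold for every convex polytope, and more
generally for every polyhedron that satisfies the curvature bound itself
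(Theorem~\ref{Thm:poly}). They also yield a compact unfolding for every
semi-dispersing billiard without cusps, including the gas of hard balls on a
torus (Theorem~\ref{Thm:billiard}).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main results}
\label{sec:main}

Our conventions for $\CAT(\kappa)$ spaces follow~\cite{BH}. A geodesic is a
shortest path, parametrized by arc length, and $D(p,r)$ is the closed ball of
radius $r$ about~$p$. A length space has {\bf curvature $\le\kappa$} if every
point is the center of a ball that is $\CAT(\kappa)$. All sufficiently small
balls about the point are then convex and $\CAT(\kappa)$. A closed set $B$ is
{\bf locally convex} if, for each $p\in B$, the set $B\cap D(p,r)$ is convex
for all sufficiently small~$r$.

Let $M$ be a compact length space, and let $B_1,\dots,B_m$ be non-empty closed
subsets, the {\bf walls}. Write $S=\{1,\dots,m\}$, and set
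$$
I(x)=\{i\in S\mid x\in B_i\}\,,\qquad B_I=\bigcap_{i\in I}B_i
$$
for $x\in M$ and $I\subset S$.

The pattern of the gluing is specified by a {\bf marked group}. By this we mean
a group $G$, generated by involutions $s_1,\dots,s_m$, that admits
homomorphisms $\chi_i:G\to\ZZ/2$ with $\chi_i(s_j)=\delta_{ij}$. The subgroup
generated by $\{s_i\mid i\in I\}$ is denoted by $G_I$. The {\bf unfolding} of
$M$ by $G$ is the quotient
$$
X(G,M)=(G\times M)/\!\sim\,,\qquad
(g,x)\sim(h,x)\ \Longleftrightarrow\ g^{-1}h\in G_{I(x)}\,.
$$
We write $[g,x]$ for its points, and call $\{[g,x]\mid x\in M\}$ the
{\bf sheet} of~$g$. Thus the sheets of $g$ and $gs_i$ are glued along~$B_i$.
The {\bf folding map} $f([g,x])=x$ takes each sheet onto~$M$, and $G$ acts on
the unfolding by $h[g,x]=[hg,x]$. The unfolding is called {\bf finite} if $G$
is finite.

A {\bf chain} with $k$ links consists of elements $g_1,\dots,g_k\in G$ and
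points $x_0,\dots,x_k\in M$ such that
\begin{equation}
\label{eq:chain}
g_j^{-1}g_{j+1}\in G_{I(x_j)}\qquad (0<j<k)\,.
\end{equation}
It joins $[g_1,x_0]$ to $[g_k,x_k]$, and its length is
$\sum_j d(x_{j-1},x_j)$. We picture it as a curve whose $j$-th link is a
geodesic in the sheet of $g_j$. The distance between two points of $X(G,M)$ is
the infimum of the lengths of the chains that join them.

\begin{Thm}[Finite unfolding]\label{Thm:main}
Let $\kappa\in\RR$. There exists a finite marked group $G$ such that $X(G,M)$
has curvature $\le\kappa$, if and only if
\begin{itemize}
\item[(U1)] $M$ has curvature $\le\kappa$;
\item[(U2)] the walls are locally convex; and
\item[(U3)] there is a constant $C\ge1$ such that every $p\in M$ has a
neighborhood where
$$
d(x,B_I)\le C\max_{i\in I}d(x,B_i)
$$
for all non-empty $I\subset I(p)$.
\end{itemize}
In that case, $G$ can be chosen to depend only on $m$ and $C$.
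\end{Thm}

Condition (U3) is the non-degeneracy condition of~\cite{BFK}, imposed at all
points of~$M$. It fails, for instance, where two discs touch each other. Since
$I(p')\subset I(p)$ for $p'$ close to $p$, compactness allows us to verify it
with a constant that depends on~$p$.

Our first application concerns polyhedra. Let $M^n_\kappa$ be the simply
connected space of dimension $n$ and constant curvature~$\kappa$. By a
{\bf polyhedron} we mean a finite simplicial complex $P$ built from geodesic
simplices in $M^n_\kappa$, with its length metric, that is a pseudomanifold
with boundary. That is, $P$ is a union of $n$-simplices, each $(n-1)$-simplex
lies in one or two of them, and any two $n$-simplices are connected by a
sequence of $n$-simplices in which consecutive ones share an $(n-1)$-simplex.
The $(n-1)$-simplices that lie in only one $n$-simplex form the boundary, and a
pseudomanifold is closed if there are none. We partition the boundary
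$(n-1)$-simplices into classes, call the union of each class a {\bf face}, and
use the faces as walls.

\begin{Thm}[Polyhedra]\label{Thm:poly}
If a polyhedron $P$ has curvature $\le\kappa$ and its faces are locally convex,
then some finite unfolding of $P$ is a closed pseudomanifold of curvature
$\le\kappa$, which is orientable if $P$ is. When each boundary $(n-1)$-simplex
is a face by itself, the second hypothesis follows from the first.
\end{Thm}

By Theorem~\ref{Thm:main}, neither hypothesis can be omitted. Both are
satisfied by a convex polytope with its facets.

\begin{Cor}\label{cor:convex}
For every compact convex polytope in Euclidean or hyperbolic space of any
dimension, finitely many copies can be glued along corresponding facets into a
closed orientable pseudomanifold of curvature $\le0$ or $\le-1$, respectively.
\end{Cor}

Next, let $M$ be a closed connected Riemannian manifold, and let the walls be
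locally convex compact domains with smooth boundaries. These data define a
{\bf semi-dispersing billiard} on the table
$Q=M\setminus\bigcup_i\operatorname{int}B_i$. A {\bf trajectory} is a
unit-speed broken Riemannian geodesic in $Q$ whose break points form a discrete
set of times, and which at each of them is reflected by the boundary of a wall
according to the usual law. We call $p\in M$ {\bf regular} if some tangent
vector at $p$ points strictly into every wall whose boundary contains~$p$. The
billiard has {\bf no cusps} if all points of $Q$ are regular.

\begin{Thm}[Billiards]\label{Thm:billiard}
Consider a semi-dispersing billiard without cusps on a closed manifold $M$ of
sectional curvature $\le\kappa$. There exist a compact length space $X$ of
curvature $\le\kappa$ and a $1$-Lipschitz map $f:X\to M$ such that
\begin{itemize}
\item[(a)] $X$ is the union of finitely many subsets that are mapped
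isometrically onto $M$ by~$f$, and
\item[(b)] every trajectory has the form $f\circ\gamma$ for a local geodesic
$\gamma$ in~$X$.
\end{itemize}
\end{Thm}

The space $X$ has no boundary, in the sense that every geodesic can be
extended, and the theorem is false in general for tables with cusps
(Proposition~\ref{prop:cusp} and the remark that follows it).

\begin{Cor}\label{cor:balls}
Consider $n$ hard balls of radius $r<1/4$ and arbitrary masses in
$\RR^d/\ZZ^d$. For all but finitely many values of $r$, the conclusion of
Theorem~\ref{Thm:billiard} holds with $\kappa=0$ for the billiard that
describes their motion.
\end{Cor}

The necessity of the three conditions is proved in Section~\ref{sec:conditions}.
For the sufficiency, we compare a finite unfolding with the infinite one
defined by the free product
$$
W=\langle s_1,\dots,s_m\mid s_1^2=\dots=s_m^2=1\rangle\,.
$$
Locally, the latter is $\CAT(\kappa)$ by Reshetnyak's theorem. In
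Section~\ref{sec:free} we show that under (U3), each of its geodesics is a
chain with a bounded number of links (Proposition~\ref{prop:links}). The same
is then true for every quotient, and so a geodesic triangle in a quotient is
described by a relation with a bounded number of factors from the subgroups
$G_I$. In Section~\ref{sec:finite} we use finite groups in which all such
relations lift to~$W$ (Proposition~\ref{prop:group}). For these groups, every
small triangle is the image of a triangle in the infinite unfolding with the
same side lengths, and it inherits the comparison inequality
(Proposition~\ref{prop:quotient}). The applications follow in
Section~\ref{sec:applications}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Motivation and related work}
\label{sec:related}

Unfoldings translate questions about billiards into questions about geodesics
in spaces with an upper curvature bound. In this way, Burago, Ferleger, and
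Kononenko obtained uniform bounds on the number of
collisions~\cite{BFK,BFK-global}, and estimates on the topological entropy and
the number of periodic trajectories~\cite{BFK-survey}. Their spaces depend on
the sequence of walls that a trajectory visits. A single compact space for all
trajectories would place the billiard flow inside the geodesic flow of a
compact nonpositively curved space. The problem of constructing one, and its
special case for polyhedra, is discussed in the survey~\cite{BFK-survey} and in
Burago's lecture at the 1998 International Congress~\cite{Bur}.

The same authors, together with Kleiner, solved the problem for
three-dimensional polyhedra, and for three-dimensional manifolds with corners
whose faces are convex~\cite{BFKK}. In higher dimensions the difficulty is that
curvature is no longer controlled by the angles around faces of codimension
two. Short closed geodesics must be excluded from the links of all faces at
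once, and at first this was not known to be possible even for the regular
four-dimensional simplex. Januszkiewicz and \'Swi\k{a}tkowski settled the case
of simplices of all dimensions with their theory of simplicial nonpositive
curvature~\cite{JS}. Their argument works with links that are again built from
simplices. To our knowledge, the problem has remained open for general
polytopes of dimension four and higher, and for billiards with curved walls.

The space $X(G,M)$ is the standard construction from the theory of reflection
groups, see~\cite[Chapter~5]{Davis}. For polyhedral walls, inequality (U3) goes
back to Hoffman~\cite{Hof}. Proposition~\ref{prop:links} is a version of the
collision estimates in~\cite{BFK,BFK-global}. A closely related statement for
convex sets in Euclidean space can be found in the account of Alexander,
Kapovitch, and Petrunin~\cite[Chapter~2]{AKP}. We include a proof because we
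need the bound for all geodesics, including those that run inside a wall or
through a corner.

The finite groups that we use are due to Otto. They arose in finite model
theory, as groups whose Cayley graphs contain no short cycles of
cosets~\cite{Otto,Otto2}. Proposition~\ref{prop:group} is a reformulation of
his theorem, and its proof, which we give in full, is his construction. Our
contribution is to show that this algebraic property, combined with the
collision estimate, forces an upper curvature bound on a finite gluing. The
argument involves no links, and therefore applies equally to polyhedra and to
curved walls.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Conditions (U1), (U2), and (U3)}
\label{sec:conditions}

We first record some properties of the distance on $X=X(G,M)$, where $G$ is any
marked group.

\begin{lem}\label{lem:metric}
The distance is a length metric on $X$, and $G$ acts by isometries. The folding
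map is $1$-Lipschitz, and an isometry on each sheet. If
$\chi_i(g)\ne\chi_i(h)$, then
\begin{equation}
\label{eq:cross}
d([g,x],[h,y])\ge\min_{z\in B_i}\bigl(d(x,z)+d(z,y)\bigr)\,.
\end{equation}
In particular, every $\sigma\in G$ with $\chi_i(\sigma)=1$ satisfies
\begin{equation}
\label{eq:displace}
d(\xi,\sigma\xi)\ge2\,d(f(\xi),B_i)\qquad(\xi\in X)\,.
\end{equation}
\end{lem}

\begin{proof}
A chain from $[g,x]$ to $[h,y]$ has length at least $d(x,y)$, with equality for
a chain with one link. Suppose that $x=y$, and that the chain is shorter than
the distance from $x$ to every wall that does not contain~$x$. Then
$I(x_j)\subset I(x)$ for all $j$, and so $g^{-1}h\in G_{I(x)}$. Hence distinct
points have positive distance. Distances are finite because the walls are
non-empty, and the remaining claims in the first two sentences are immediate
from the definition.

The homomorphism $\chi_i$ vanishes on $G_{I(z)}$ for $z\notin B_i$. If none of
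the points $x_0,\dots,x_k$ of a chain from $[g,x]$ to $[h,y]$ lies in $B_i$,
then $\chi_i(g)=\chi_i(g_1)=\dots=\chi_i(g_k)=\chi_i(h)$. This proves
Eq.~\eqref{eq:cross}.
\end{proof}

Note that a finite unfolding is compact.

\begin{prop}\label{prop:necessary}
If a finite unfolding has curvature $\le\kappa$, then {\rm (U1)}, {\rm (U2)},
and {\rm (U3)} hold.
\end{prop}

\begin{proof}
Fix $p\in M$, and let $D$ be a small ball about $[1,p]$. Then $D$ is convex and
$\CAT(\kappa)$, and its points are joined by unique geodesics. Each sheet is an
isometrically embedded geodesic space, and therefore meets $D$ in a convex set.
This gives (U1). It also gives (U2), since the sheets of $1$ and $s_i$
intersect precisely in their copies of~$B_i$.

Let $I\subset I(p)$ be non-empty. The group $G_I$ fixes $[1,p]$ and
preserves~$D$. For $x$ close to $p$, set $\delta=\max_{i\in I}d(x,B_i)$. Each
generator of $G_I$ moves $[1,x]$ by at most $2\delta$, and so the orbit of
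$[1,x]$ under $G_I$ has diameter at most $2|G|\delta$. This orbit has a unique
circumcenter $c$ in $D$, see~\cite[Proposition~II.2.7]{BH}. The circumcenter is
fixed by $G_I$, and $d(c,[1,x])\le2|G|\delta$. By Eq.~\eqref{eq:displace} we
have $f(c)\in B_I$. Thus (U3) holds with $C=2|G|$.
\end{proof}

The next two propositions verify (U3) in the cases that we need.

\begin{prop}\label{prop:subcomplex}
Any finite family of subcomplexes of a polyhedron satisfies {\rm (U3)}.
\end{prop}

\begin{proof}
Up to a bi-Lipschitz homeomorphism, we may assume that the simplices are
Euclidean. Denote by $x_v$ the barycentric coordinate of $x$ at the vertex~$v$.
After a barycentric subdivision, each $B_i$ is the full subcomplex on its
vertex set $V_i$, and $B_I$ is the full subcomplex on
$V_I=\bigcap_{i\in I}V_i$. The function $\mu_i(x)=\sum_{v\notin V_i}x_v$ is
Lipschitz and vanishes on~$B_i$. Therefore
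$$
\mu_I(x):=\sum_{v\notin V_I}x_v\le\sum_{i\in I}\mu_i(x)
\le c\max_{i\in I}d(x,B_i)
$$
for some constant $c$. Near a point of $B_I$ we have $\mu_I(x)<1/2$. Setting
the coordinates outside $V_I$ to zero and renormalizing, we obtain a point of
$B_I$ that lies in the same simplex as $x$, at a distance bounded by a constant
multiple of $\mu_I(x)$.
\end{proof}

\begin{prop}\label{prop:regular}
For finitely many compact domains with smooth boundaries in a Riemannian
manifold, the inequality in {\rm (U3)} holds, with some constant, near every
regular point.
\end{prop}

\begin{proof}
Let $p$ be regular, and let $v$ be a vector as in the definition. Domains that
contain $p$ in their interior may be ignored. In a chart about $p$, write the
other domains through $p$ as $B_i=\{\phi_i\le0\}$, where $\phi_i$ is smooth and
$\partial_v\phi_i\le-1$. For $x$ close to $p$, let $\delta$ be the maximum of
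$0$ and the numbers $\phi_i(x)$ with $i\in I$. Then $x+\delta v\in B_I$. Since
the functions $\phi_i$ are Lipschitz, $\delta$ is bounded by a constant
multiple of $\max_{i\in I}d(x,B_i)$.
\end{proof}

Condition (U3) is invariant under bi-Lipschitz homeomorphisms, and holds for
the facets of an orthant. Hence Theorem~\ref{Thm:main} also applies, in every
dimension, to compact Riemannian manifolds with corners and embedded faces that
satisfy (U1) and (U2).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Geodesics in the infinite unfolding}
\label{sec:free}

In this section we work with a {\bf local model}. It consists of a compact
$\CAT(\kappa)$ space $U$ and closed convex walls $A_1,\dots,A_m\subset U$ with
a common point~$p$, subject to two requirements. First, $U=D(p,r)$, where
$$
4r\sqrt{\kappa'}\le\pi\,,\qquad \kappa'=\max\{\kappa,1\}\,.
$$
Second, for some $C\ge1$,
\begin{equation}
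\label{eq:regular}
d(x,A_J)\le C\max_{i\in J}d(x,A_i)
\end{equation}
for all $x\in U$ and all non-empty $J\subset S$. The point over $p$ belongs to
every sheet, and so every unfolding of $U$ has diameter at most $2r$. Set
$Y=X(W,U)$.

\begin{lem}\label{lem:free}
Let $v,v'\in W$, and let $s_{i_1}\cdots s_{i_k}$ be the reduced word for
$v^{-1}v'$. Then
\begin{equation}
\label{eq:dist}
d([v,x],[v',x'])=\min_{z_j\in A_{i_j}}
\bigl(d(x,z_1)+d(z_1,z_2)+\dots+d(z_k,x')\bigr)\,.
\end{equation}
The space $Y$ is $\CAT(\kappa)$ and uniquely geodesic, and its sheets are
convex.
\end{lem}

\begin{proof}
The minimum exists by compactness, and is the length of a chain. Conversely,
any chain between the two points can be refined, by inserting links of length
zero, so that its group elements form a walk from $v$ to $v'$ in the Cayley
tree of $W$, and so that an edge labeled $i$ is crossed only at a point
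of~$A_i$. This walk crosses the edges of the path from $v$ to $v'$ in their
natural order. Retaining only the points where they are first crossed, we
obtain Eq.~\eqref{eq:dist} from the triangle inequality.

Consider the union of the sheets indexed by a finite subtree. By
Eq.~\eqref{eq:dist}, adding a leaf to the subtree amounts to gluing a copy of
$U$ along the convex set $A_i$ in the neighboring sheet. Reshetnyak's theorem
states that two $\CAT(\kappa)$ spaces glued along isometric complete convex
subsets form a $\CAT(\kappa)$ space~\cite[Theorem~II.11.1]{BH}. By induction,
each of these finite unions is $\CAT(\kappa)$, and it is uniquely geodesic by
the bound on the diameter. Every finite subset of $Y$ lies in such a union.
Hence $Y$ has the same two properties, and the sheets, being geodesic
subspaces, are convex.
\end{proof}

We will use the following consequence of the curvature bound. If $\gamma$ and
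$\gamma'$ are geodesics in $Y$ of the same length $\ell$ that start at the same
point, then
\begin{equation}
\label{eq:thin}
d(\gamma(\lambda\ell),\gamma'(\lambda\ell))\le
3\lambda\,d(\gamma(\ell),\gamma'(\ell))\qquad(0\le\lambda\le1)\,.
\end{equation}
Indeed, $Y$ is $\CAT(\kappa')$ by~\cite[Theorem~II.1.12]{BH}. Rescale so that
$\kappa'=1$ and $0<\ell\le\pi/2$. In the isosceles comparison triangle on the
unit sphere, the distance $d_\lambda$ between the two comparison points
satisfies
$$
\frac{d_\lambda}{\pi}\le\sin\frac{d_\lambda}2
=\frac{\sin\lambda\ell}{\sin\ell}\,\sin\frac{d_1}2
\le\frac{\pi\lambda}2\cdot\frac{d_1}2\,.
$$

\begin{prop}[Geodesics have few links]\label{prop:links}
Every geodesic in $Y$ is a chain with at most $(18C^2+3)^m$ links.
\end{prop}

\begin{proof}
Let $\gamma:[0,\ell]\to Y$ be a geodesic from the sheet of $v$ to the sheet
of~$v'$. We show by induction on $q$ that $(18C^2+3)^q$ links suffice if the
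reduced word for $v^{-1}v'$ has at most $q$ distinct letters. For $q=0$ this is
the convexity of the sheets.

We may assume that $v=1$ and $v'=s_{i_1}\cdots s_{i_k}$, where the set
$J=\{i_1,\dots,i_k\}$ has $q\ge1$ elements. Put $w_j=s_{i_1}\cdots s_{i_j}$ and
$w_0=1$. By Lemma~\ref{lem:free}, the geodesic passes through the sheets of
$w_0,\dots,w_k$ in this order, and it crosses from the sheet of $w_{j-1}$ to
that of $w_j$ at a time $\tau_j$ with $f(\gamma(\tau_j))\in A_{i_j}$. Here
$\tau_1\le\dots\le\tau_k$. Set
$$
h(t)=d(f(\gamma(t)),A_J)\,.
$$
If $h(t)=0$ for some $t$, then $\gamma(t)$ lies in the sheet of every element
of $W_J$. In that case $\gamma$ is a chain with two links, by convexity of the
first and last sheets. Assume from now on that $h>0$.

We claim that for $t\ne\tau_j$ and $s$ between $\tau_j$ and $t$,
\begin{equation}
\label{eq:key}
d(f(\gamma(s)),A_{i_j})\le3\,\frac{|s-\tau_j|}{|t-\tau_j|}\,h(t)\,.
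\end{equation}
Consider the reflection $\sigma=w_{j-1}s_{i_j}w_{j-1}^{-1}\in W_J$. It fixes
$\gamma(\tau_j)$. It also fixes the copy of $A_J$ that is common to the sheets
of $w_0,\dots,w_k$, and therefore
$d(\gamma(t),\sigma\gamma(t))\le2h(t)$. On the other hand,
$d(\gamma(s),\sigma\gamma(s))\ge2\,d(f(\gamma(s)),A_{i_j})$ by
Eq.~\eqref{eq:displace}. The claim follows by applying Eq.~\eqref{eq:thin} to
the part of $\gamma$ between $\tau_j$ and $t$, and to its image under~$\sigma$.

Read the word for $v'$ from left to right, and end a block as soon as all
letters of $J$ have occurred in it. This produces $b$ complete blocks and a
remainder, possibly empty, in which some letter is missing. Let $t_a$ be the
crossing time of the last letter in the $a$-th block, and put $t_0=0$ and
$\delta_a=t_a-t_{a-1}$. The interval $[t_{a-1},t_a]$ contains a crossing time
for each letter of $J$. In particular $\delta_a>0$, since $h>0$. For
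$1\le a\le b$, Eqs.~\eqref{eq:regular} and~\eqref{eq:key} give
\begin{align}
\label{eq:forward}
h(t_a)&\le3C\,\frac{\delta_a}{t-t_{a-1}}\,h(t)&&(t\ge t_a)\,,\\
\label{eq:backward}
h(t_{a-1})&\le3C\,\frac{\delta_a}{t_a-t}\,h(t)&&(t\le t_{a-1})\,.
\end{align}
Both fractions are at most one. Hence
\begin{equation}
\label{eq:comparable}
h(t_a)\le3C\,h(t)\qquad(1\le a\le b-1,\ 0\le t\le\ell)\,.
\end{equation}

Now let $2\le a\le b-1$. We take $t=t_{b-1}$ in Eq.~\eqref{eq:forward} and
$t=t_1$ in Eq.~\eqref{eq:backward}, and use Eq.~\eqref{eq:comparable} to cancel
the values of $h$. The result is
$$
t_{b-1}-t_{a-1}\le9C^2\delta_a\,,\qquad t_a-t_1\le9C^2\delta_a\,,
$$
and consequently $t_{b-1}-t_1\le18C^2\delta_a$. Since these $b-2$ numbers
$\delta_a$ add up to $t_{b-1}-t_1$, we conclude that $b\le18C^2+2$.

Finally, cut $\gamma$ at the times $t_1,\dots,t_b$. Each of the $b+1$ pieces
joins two sheets that differ by a block without its last letter, or by the
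remainder. These words have at most $q-1$ distinct letters, and the inductive
hypothesis completes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Finite groups and the lifting of triangles}
\label{sec:finite}

Every marked group $G$ is a quotient of $W$, and $W_I$ maps onto~$G_I$. We say
that $G$ has the {\bf $N$-lifting property} if, for every relation
$$
h_1\cdots h_k=1\,,\qquad h_j\in G_{I_j}\,,\quad k\le N\,,
$$
there are preimages $w_j\in W_{I_j}$ of the $h_j$ with $w_1\cdots w_k=1$. Here
$I_1,\dots,I_k$ are arbitrary subsets of $S$, and there is no restriction on
the word lengths of the factors. The property is inherited by the subgroups
$G_I$, regarded as marked groups with generators indexed by~$I$.

\begin{prop}[Otto]\label{prop:group}
For every $m$ and every $N\ge2$, there is a finite marked group with the
$N$-lifting property.
\end{prop}

\begin{proof}
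Consider graphs whose edges are colored by $S$, with at most one edge of each
color at each vertex. The group $W$ acts on the vertices of such a graph from
the right: $s_i$ exchanges the ends of each edge of color $i$, and fixes all
other vertices. We say that a marked group $G$ acts on the graph if this action
factors through~$G$. An example is the Cayley graph $\Gamma(G_I)$, with vertex
set $G_I$ and edges $\{g,gs_i\}$ of color $i\in I$.

A {\em string} over $G$ is a graph assembled from copies
$\Gamma_1,\dots,\Gamma_k$ of Cayley graphs
$\Gamma(G_{I_1}),\dots,\Gamma(G_{I_k})$, where $k\le N$. For each $j<k$, a left
coset of $G_{I_j\cap I_{j+1}}$ in $\Gamma_j$ is identified by a left
translation with a left coset of the same subgroup in $\Gamma_{j+1}$, together
with the edges whose colors lie in $I_j\cap I_{j+1}$. For $1<j<k$, the two
cosets used in $\Gamma_j$ are required to be disjoint. Each vertex then lies on
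at most one edge of each color, and $W_{I_j}$ acts on $\Gamma_j$ by right
multiplication. The {\em rank} of the string is $\max_j|I_j|$. If $G$ is
finite, there are only finitely many strings up to isomorphism.

We construct, by induction on $r$, a finite marked group $G$ with the property
$$
P(r):\qquad G\ \text{acts on every string over $G$ of rank at most $r$}\,.
$$
Observe that $P(r)$ implies
\begin{equation}
\label{eq:intersection}
G_I\cap G_J=G_{I\cap J}\qquad(|I|,|J|\le r)\,.
\end{equation}
To see this, glue $\Gamma(G_I)$ to $\Gamma(G_J)$ along $G_{I\cap J}$. An
element $g\in G_I\cap G_J$ takes the vertex $1$ to the vertex $g$ in the first
copy, and also to the vertex $g$ in the second copy. Hence $g$ lies in the
overlap.

The group $(\ZZ/2)^m$ satisfies $P(0)$. Suppose that $G$ satisfies $P(r)$. Form
the disjoint union of $\Gamma(G)$ and all strings over $G$ of rank at most
$r+1$, and let $G'$ be the image of $W$ in the permutation group of this finite
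graph. Then $G'$ maps onto $G$, and is therefore a finite marked group. We
claim that $G'_I\to G_I$ is an isomorphism whenever $|I|\le r+1$. Granting
this, $G$ and $G'$ have the same strings of rank at most $r+1$, and so $G'$
satisfies $P(r+1)$.

To prove the claim, take a string over $G$ of rank at most $r+1$, delete the
edges whose colors are not in $I$, and let $\Delta$ be a connected component of
what remains. We must show that an element of $W_I$ that is trivial in $G$ acts
trivially on~$\Delta$. The deletion splits $\Gamma_j$ into cosets of
$G_{I\cap I_j}$. We have
$$
G_{I\cap I_j}\cap G_{I_j\cap I_{j\pm1}}=G_{I\cap I_j\cap I_{j\pm1}}\,.
$$
This is obvious if one of the two index sets on the left equals $I_j$, and
otherwise it follows from Eq.~\eqref{eq:intersection}. Thus a coset of
$G_{I\cap I_j}$ in $\Gamma_j$ either misses $\Gamma_{j\pm1}$ or meets it in a
single coset of $G_{I\cap I_j\cap I_{j\pm1}}$, which is contained in a single
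coset of $G_{I\cap I_{j\pm1}}$. It follows that $\Delta$ is itself a string
over $G$, with index sets $I\cap I_j$ for $j$ in some interval. If
$I\subset I_j$ for one of these $j$, then the corresponding coset is invariant
under $W_I$, and $\Delta$ is a copy of $\Gamma(G_I)$. Otherwise $\Delta$ has
rank at most $r$, and $G$ acts on it by $P(r)$. In both cases the claim
follows.

It remains to show that $P(m)$ implies the $N$-lifting property. We use
induction on the number $k$ of factors. The case $k=1$ is trivial, and the case
$k=2$ follows from Eq.~\eqref{eq:intersection}. Let $3\le k\le N$, and suppose
first that for some $j$ with $1<j<k$,
$$
h_j=ab\,,\qquad a\in G_{I_{j-1}\cap I_j}\,,\quad b\in G_{I_j\cap I_{j+1}}\,.
$$
Then $h_1\cdots(h_{j-1}a)(bh_{j+1})\cdots h_k=1$ is a relation with $k-1$
factors. Lift it, and let $w'_{j-1}$ and $w'_{j+1}$ be the lifts of the two
modified factors. Choose preimages $\tilde a\in W_{I_{j-1}\cap I_j}$ and
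$\tilde b\in W_{I_j\cap I_{j+1}}$ of $a$ and $b$. Setting
$$
w_{j-1}=w'_{j-1}\tilde a^{-1}\,,\qquad w_j=\tilde a\tilde b\,,\qquad
w_{j+1}=\tilde b^{-1}w'_{j+1}\,,
$$
and keeping the other lifts, we obtain a lift of the original relation.

If there is no such $j$, then the cosets $G_{I_{j-1}\cap I_j}$ and
$h_jG_{I_j\cap I_{j+1}}$ are disjoint for $1<j<k$. We may then form a string by
identifying $h_jg\in\Gamma_j$ with $g\in\Gamma_{j+1}$ for all
$g\in G_{I_j\cap I_{j+1}}$ and $j<k$. By $P(m)$, the group $G$ acts on it, and
the product $h_1\cdots h_k$ takes the vertex $1$ of $\Gamma_1$ to the vertex
$h_k$ of $\Gamma_k$. Since $\Gamma_1$ and $\Gamma_k$ are disjoint, this
contradicts $h_1\cdots h_k=1$.
\end{proof}

\begin{prop}\label{prop:quotient}
Let $U$ be a local model as in Section~\ref{sec:free}, and put
$L=(18C^2+3)^m$. If $G$ is a finite marked group with the $N$-lifting property
for some $N\ge3L$, then $X=X(G,U)$ is $\CAT(\kappa)$.
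\end{prop}

\begin{proof}
The quotient map $W\to G$ induces a map $\pi:Y\to X$. It takes chains to chains
of the same length, and is therefore $1$-Lipschitz. Conversely, every chain in
$X$ is the image of a chain in $Y$, since each of the elements in
Eq.~\eqref{eq:chain} has a preimage in $W_{I(x_j)}$.

Given a chain in $X$, lift it to $Y$, replace the lift by the geodesic between
its endpoints, and project back. By Proposition~\ref{prop:links}, we obtain a
chain with the same endpoints and at most $L$ links that is not longer than the
original one. Now $G$ is finite, $U$ is compact, and
Eq.~\eqref{eq:chain} is a closed condition on $x_j$. Hence any two points of
$X$ are joined by a geodesic that is a chain with at most $L$ links. Call such
geodesics {\em admissible}.

Consider a triangle with admissible sides. Its boundary is a closed chain,
given by $g_1,\dots,g_k$ and $x_0,\dots,x_k=x_0$ with $k\le3L$. With
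$g_{k+1}=g_1$, the elements
$$
h_j=g_j^{-1}g_{j+1}\in G_{I(x_j)}\qquad(1\le j\le k)
$$
satisfy $h_1\cdots h_k=1$. Let $w_j\in W_{I(x_j)}$ be preimages with
$w_1\cdots w_k=1$. Choose a preimage $v_1\in W$ of $g_1$, and set
$v_{j+1}=v_jw_j$. Then $v_1,\dots,v_k$ and $x_0,\dots,x_k$ define a closed
chain in $Y$, which $\pi$ maps onto the boundary of the triangle, preserving
arc length.

The lift of each side is a geodesic, because a shorter curve with the same
endpoints would project to a shortcut in $X$. We have thus found a geodesic
triangle in $Y$ with the same side lengths, and hence with the same comparison
triangle. Let $\xi,\eta$ be points on the original triangle, let
$\tilde\xi,\tilde\eta$ be their lifts, and let $\bar\xi,\bar\eta$ be their
comparison points. By Lemma~\ref{lem:free},
$$
d(\xi,\eta)\le d(\tilde\xi,\tilde\eta)\le d(\bar\xi,\bar\eta)\,.
$$
This is the $\CAT(\kappa)$ inequality for triangles with admissible sides.

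Finally, let $\zeta$ lie on an arbitrary geodesic from $\xi$ to $\eta$. A
triangle with vertices $\xi,\zeta,\eta$ and admissible sides has a degenerate
comparison triangle, and so $\zeta$ lies on its side from $\xi$ to~$\eta$. It
follows that geodesics in $X$ are unique, and that all of them are admissible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:main}]
The conditions are necessary by Proposition~\ref{prop:necessary}. Assume that
they hold, and let $G$ be a finite marked group with the $N$-lifting property
for an integer
$$
N\ge3\,(72C^2+3)^m\,.
$$
Since $G$ acts by isometries, it suffices to show that for each $p\in M$, some
ball about $[1,p]$ is $\CAT(\kappa)$.

Let $I=I(p)$. Choose $r>0$ with $4r\sqrt{\kappa'}\le\pi$, so small that all
balls about $p$ of radius at most $2r$ are convex and $\CAT(\kappa)$, miss the
walls $B_i$ with $i\notin I$, meet the other walls in convex sets, and lie in
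the neighborhood from (U3). Set $U=D(p,r)$ and $A_i=B_i\cap U$ for $i\in I$.

Given $x\in U$ and a non-empty set $J\subset I$, let $y$ be a point of $B_J$
nearest to $x$. Then $d(p,y)\le r+d(x,y)\le2r$, and so the geodesic from $y$ to
$p$ lies in $B_J$. It reaches $U$ after a distance of at most $d(x,y)$.
Therefore
$$
d(x,A_J)\le2\,d(x,B_J)\le2C\max_{i\in J}d(x,A_i)\,.
$$
Thus $U$ is a local model with at most $m$ walls and constant $2C$. By
Proposition~\ref{prop:quotient}, the space $X(G_I,U)$ is $\CAT(\kappa)$.

A chain in $X(G,M)$ that starts at $[1,p]$ and has length less than $r$
involves only points of $U$ and elements of $G_I$. Hence the balls of radius
$r/3$ about $[1,p]$ in $X(G,M)$ and in $X(G_I,U)$ consist of the same points.
Two of these points are at distance at most $2r/3$ in either space, and any
chain of length less than $r$ between them again involves only points of $U$
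and elements of~$G_I$. The two balls are therefore isometric. Since the second
one is a convex subset of a $\CAT(\kappa)$ space, this proves the theorem.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Polyhedra and billiards}
\label{sec:applications}

\begin{proof}[Proof of Theorem~\ref{Thm:poly} and Corollary~\ref{cor:convex}]
By Proposition~\ref{prop:subcomplex} and Theorem~\ref{Thm:main}, there is a
finite unfolding $X=X(G,P)$ of curvature $\le\kappa$. The set $I(x)$ is
constant on each open simplex, and so the barycentric subdivisions of the
sheets fit together to a triangulation of~$X$.

An open $(n-1)$-simplex of $P$ that is not in the boundary meets no wall, and
each of its copies lies in two $n$-simplices of one sheet. An open boundary
$(n-1)$-simplex meets exactly one wall $B_i$, and each of its copies belongs to
exactly two sheets, those of $g$ and $gs_i$ for some~$g$. Since the $s_i$
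generate $G$, it follows that $X$ is a closed pseudomanifold. If $P$ is
oriented, we orient the sheet of $g$ with the sign
$(-1)^{\chi_1(g)+\dots+\chi_m(g)}$. The sheets of $g$ and $gs_i$ then induce
opposite orientations on their common face, and $X$ is oriented.

A straight segment in a simplex is a local geodesic of $P$, because each of its
interior points lies in the interior of a simplex that contains the whole
segment. In a small $\CAT(\kappa)$ ball, short local geodesics are the unique
geodesics between their endpoints~\cite[Proposition~II.1.4]{BH}. Hence all
simplices are locally convex if $P$ has curvature $\le\kappa$.

Finally, a convex polytope in $M^n_\kappa$ with $\kappa\le0$ is
$\CAT(\kappa)$, its facets are convex, and it can be triangulated so that the
facets are subcomplexes. This gives the corollary.
\end{proof}

The walls of a billiard without cusps may violate (U3) at points far from the
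table. We avoid such points by cutting the walls into small pieces.

\begin{proof}[Proof of Theorem~\ref{Thm:billiard}]
The manifold $M$ satisfies (U1), see~\cite[Theorem~II.1A.6]{BH}. The regular
points form an open set containing $Q$. Choose $\eps>0$ so small that all
points within distance $2\eps$ of $Q$ are regular, that $10\eps$ is less than
the injectivity radius, and that every ball of radius at most $10\eps$ has the
following properties: it is convex, it meets each wall in a convex set, and the
distance from any of its points is a convex function on it.

Cover $Q$ by finitely many balls $D(q_\alpha,\eps)$ with $q_\alpha\in Q$. For
each $I\subset S$ and each non-empty set $\mathcal A$ of indices, put
$$
\rho_{I,\mathcal A}=\inf_{x\in B_I}\ \max_{\alpha\in\mathcal A}d(x,q_\alpha)\,,
$$
where $B_\emptyset=M$. Fix a radius $\rho\in(\eps,2\eps)$ that differs from
these finitely many values, and let $D_\alpha=D(q_\alpha,\rho)$. As new walls
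we take the non-empty sets
$$
B_{i\alpha}=B_i\cap D_\alpha\,.
$$
They are locally convex.

To verify (U3), let $p$ lie in one of the new walls, and set
$I=\{i\mid p\in B_i\}$ and $\mathcal A=\{\alpha\mid p\in D_\alpha\}$. Then
$\rho_{I,\mathcal A}\le\rho$, and the inequality is strict by the choice
of~$\rho$. Hence there is a point $y\in B_I$ in the interior of all $D_\alpha$
with $\alpha\in\mathcal A$. By convexity, the vector $\exp_p^{-1}(y)$ points
weakly into each $B_i$, and strictly into each $D_\alpha$, whose boundary
contains~$p$. Since $p$ is regular for the original walls, a small perturbation
of this vector points strictly into all of these domains. By
Proposition~\ref{prop:regular}, the family consisting of the domains $B_i$ and
$D_\alpha$ satisfies the inequality in (U3) near~$p$. So does the family of new
walls, because
$$
\max\{d(x,B_i),d(x,D_\alpha)\}\le d(x,B_{i\alpha})\,.
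$$
Theorem~\ref{Thm:main} now provides a finite unfolding $X$ of $M$ along the new
walls that has curvature $\le\kappa$. Its sheets and its folding map satisfy
(a).

For (b), we lift a trajectory piece by piece, starting in any sheet. Between
reflections the lift stays in one sheet, where it is a local geodesic by
Lemma~\ref{lem:metric}. At a reflection from $B_i$ at a point $c$, we choose
$\alpha$ with $c\in D_\alpha$, and pass from the current sheet $g$ to the sheet
of $gs_{i\alpha}$.

Let $x$ and $y$ be points of the trajectory shortly before and after $c$. The
function $\psi(z)=d(x,z)+d(z,y)$ is convex on $D(c,\eps)$. Its gradient at $c$
is the incoming velocity minus the outgoing velocity. By the law of reflection,
this is a nonnegative multiple of the normal that points into~$B_i$. Since
$B_i\cap D(c,\eps)$ is convex, $c$ minimizes $\psi$ on this set. If $x$ and $y$
are close enough to $c$, it therefore minimizes $\psi$ on all of $B_i$. By
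Eq.~\eqref{eq:cross},
$$
d([g,x],[gs_{i\alpha},y])\ge\min_{z\in B_{i\alpha}}\psi(z)=d(x,c)+d(c,y)\,.
$$
Thus the lift is also locally shortest at the reflection.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:balls}]
Here $M=(\RR^d/\ZZ^d)^n$, with the flat metric given by the kinetic energy. The
walls are the sets where the centers of two given balls are at distance at most
$2r$. For $r<1/4$, they are locally convex domains with smooth boundaries.

Suppose that $p$ is not regular, and represent it by a point of $[0,1]^{dn}$.
Each pair $e=\{a,b\}$ of balls in contact at $p$ gives a convex function
$$
\psi_e(x)=|x_a-x_b+k_e|\,,\qquad k_e\in\{-1,0,1\}^d\,,
$$
on $\RR^{dn}$, with $\psi_e(p)=2r$. If $\max_e\psi_e(y)<2r$ for some $y$, then
$y-p$ would point strictly into all these walls. Therefore
$2r=\min_x\max_e\psi_e(x)$. There are only finitely many choices for the set of
pairs and the vectors $k_e$, and hence only finitely many such radii. For all
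other radii, Theorem~\ref{Thm:billiard} applies.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Properties of the unfolding}
\label{sec:properties}

The following observation applies to any space with the properties in
Theorem~\ref{Thm:billiard}, whether or not it comes from a group.

\begin{prop}\label{prop:cusp}
Let $M$ be a closed Riemannian manifold. Suppose that a compact length space
$X$ of curvature $\le\kappa$ is the union of $q$ subsets that are mapped
isometrically onto $M$ by $f:X\to M$. Then every non-constant local geodesic in
$X$ can be extended. Moreover, there is an $\eps>0$ such that $f\circ\gamma$
has at most $q-1$ break points for every local geodesic $\gamma$ of length at
most~$\eps$.
\end{prop}

\begin{proof}
By compactness, there is an $\eps>0$ such that a local geodesic $\gamma$ of
length at most $\eps$ is the unique shortest path between any two of its
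points. Each of the $q$ subsets is a closed geodesic subspace, and therefore
meets $\gamma$ in a closed interval, possibly empty. On each interval,
$f\circ\gamma$ is a shortest path in $M$. Since the intervals cover $\gamma$,
there are at most $q-1$ break points. One of the intervals contains a terminal
segment of $\gamma$, which can be extended within that copy of~$M$.
\end{proof}

Near the point where two discs in a flat torus touch, there are arbitrarily
short trajectories with arbitrarily many reflections; see the introduction
of~\cite{BaI} for this example. Hence the assumption on cusps cannot be removed
from Theorem~\ref{Thm:billiard}.

Two questions are left open by our construction.

\begin{qu}
How many sheets are needed in Theorem~\ref{Thm:main}, in terms of $m$ and~$C$?
\end{qu}

Each of the $m$ steps in the proof of Proposition~\ref{prop:group} replaces a
group by a permutation group on a larger set. The resulting bound is a tower of
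exponentials whose height grows with~$m$. In the other direction,
Proposition~\ref{prop:cusp} bounds the number of sheets from below by the
number of collisions in a short time. For hard balls, the number of collisions
can be exponential in the number of balls~\cite{BuI}.

\begin{qu}
Which convex polytopes have a finite nonpositively curved unfolding that is a
topological manifold?
\end{qu}

The cube unfolds to a flat torus. The unfoldings constructed here, by contrast,
are typically singular along the faces of codimension three, since the
subgroups $G_I$ are far larger than the finite reflection groups.

\end{document}
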